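\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Ht}{\widetilde H}
\newcommand{\Dh}{\widehat D^{\times}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
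\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Sharifi's reciprocity law over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sharifi conjectured that two maps between the Eisenstein quotient of the homology of a modular curve and $K_2$ of a cyclotomic integer ring are inverse to each other. One of them, $\varpi$, is given by Steinberg symbols, and the other, $\Upsilon$, by the Galois action. We construct such maps for Shimura curves over an arbitrary totally real field $F$, and we prove the reciprocity law $\varpi\circ\Upsilon=\pm1$ on $K_2(\OO_F)\otimes\Zp$ for all primes $p\geq5$ unramified in $F$. A version for $S$-arithmetic groups holds for every odd $p$. No special units and no $p$-adic $L$-functions are used. The proof rests on the computation of the Euler number and the tame symbol of a vanishing cycle at a supersingular point.
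\end{abstract}
\tableofcontents

\section{Introduction}\label{intro}

Let $F\subset\R$ be a totally real number field and let $p$ be an odd prime. Let $D$ be a quaternion division algebra over $F$, of discriminant $\fd$, which is split at the given real place and ramified at the other ones. Fix a prime $\fn\nmid p\fd$. We denote by $X$ and $Y$ the Shimura curves over $F$ attached to $D^\times$, of maximal level and of level $\Gamma_0(\fn)$ respectively, and by $\alpha,\beta:Y\to X$ the degeneracy maps. The group
$$H=\Ker\big((\alpha_*,\beta_*):H_1(Y(\C),\Zp)\to H_1(X(\C),\Zp)^2\big)$$
is the Tate module of the $\fn$-new subvariety $A$ of the Jacobian of $Y$. Let $H_\pm$ be its eigenspaces for the complex conjugation $\varsigma$. The \emph{Eisenstein ideal} $I$ is generated by the operators $T_\fq-N\fq-1$ for $\fq\nmid\fn\fd$, by $w_\fn+1$ where $w_\fn$ is the Atkin--Lehner operator, and by $z-1$ for the central finite id\`eles $z$.

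If $F=\Q$ and $D$ is replaced by the matrix algebra, then $H$ becomes $H_1(X_0(N),\Zp)$. In that case a theorem of Mazur \cite[Proposition II.18.8]{Mazur} can be read as an isomorphism
\begin{equation}\label{eq_Mazur}
H_+/I\cdot H_+\xrightarrow{\sim}(\Z/N\Z)^\times\otimes\Zp=K_2(\Z[\tfrac1N])\otimes\Zp .
\end{equation}
For $X_1(N)$, Busuioc \cite{Busuioc} and Sharifi \cite{Sharifi} defined a map $\varpi$ which takes Manin symbols to Steinberg symbols of cyclotomic units. Sharifi also used the Galois action on the homology to define a map $\Upsilon$ in the other direction, and he conjectured that $\varpi$ and $\Upsilon$ are mutually inverse. Lecouturier and Wang \cite{LW} showed that $\varpi$ governs the next layer $I\cdot H_+/I^2\cdot H_+$ of (\ref{eq_Mazur}), provided that it is annihilated by the Eisenstein ideal. This property of $\varpi$ is now known, by work of Fukaya--Kato, Sharifi--Venkatesh, Lecouturier--Wang and Xu (see \cite{FK,SV,LW2} and the survey \cite{Sharifi2}). Fukaya and Kato proved, under some hypotheses, that $\Upsilon\circ\varpi$ is the identity after multiplication by the derivative of a $p$-adic $L$-function.

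Fukaya, Kato and Sharifi \cite{FKS} raised the problem of extending this theory to other base fields. Over an imaginary quadratic field, elliptic units provide a map $\varpi$ \cite{LSSW}, but there is no Galois action on the homology. Over a totally real field there is a Galois action, but no substitute for cyclotomic units is available. We show that the reciprocity law can nevertheless be formulated and proved over every totally real field.

Let $\KK=K_2(\OO_F[1/\fn])\otimes\Zp$, and let $W\subset\KK$ be the $p$-part of the wild kernel of $F$. We have $W=K_2(\OO_F)\otimes\Zp$ unless some completion $F_v$ with $v\mid p$ contains $\mu_p$. Let $\GG_F$ and $\GG_\infty$ be the absolute Galois groups of $F$ and of $F_\infty=F(\mu_{p^\infty})$, and let $\chi$ be the cyclotomic character. Let $\mathcal X$ be the Galois group of the maximal abelian pro-$p$ extension of $F_\infty$ in which every prime splits completely. Global duality gives a reciprocity map, recalled in \S\ref{sec_duality}:
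\begin{equation}\label{eq_rec}
\rec:\GG_\infty^{\rm ab}\,\widehat\otimes\,\Zp(1)\twoheadrightarrow\mathcal X(1)_{\Gal(F_\infty/F)}\xrightarrow{\sim}W .
\end{equation}
Finally, put $\xi=\zeta_F(-1)\prod_{v\mid\fd}(Nv-1)$.

Every element of $H$ lifts to the second homology of a finite family of $\fn$-arithmetic subgroups of $G=D^\times/F^\times$. The adjoint representation $G\to\SL_3(F)$ sends this homology to $H_2(\SL(F),\Zp)=K_2(F)\otimes\Zp$. We let $\varpi$ be one quarter of this map, and we let $e$ be one half of the Euler number. The precise definitions are in \S\ref{sec_homology}.

\begin{thm}\label{thm_main}
Assume that $[F(\mu_p):F]>2$.
\begin{enumerate}
\item The number $\xi$ lies in $\Zp$ and annihilates $W$. The above construction gives a homomorphism and a surjection
$$\varpi:H_+/I\cdot H_+\to\KK,\qquad e:H_-/I\cdot H_-\twoheadrightarrow(\Zp/\xi)(1).$$
We extend them to $H$ by zero on the other eigenspace.
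\item There is a sign $\varepsilon$ such that, for all $\sigma\in\GG_\infty$ and all $h\in H$,
$$\varpi(\sigma h-h)=\varepsilon\cdot\rec(\sigma\otimes e(h)).$$
\item The image of $\varpi$ contains $W$. If no $F_v$ with $v\mid p$ contains $\mu_p$, then $\varpi$ is surjective.
\end{enumerate}
\end{thm}

Following Sharifi, we define $\Upsilon$ by letting $\sigma-1$ act on the minus part of a distinguished class and projecting to the plus part. Our distinguished class is a vanishing cycle at a supersingular point modulo $\fn$, which we fix. Theorem \ref{thm_main} then takes the following form.

\begin{thm}\label{thm_inverse}
Assume that $p\geq5$ is unramified in $F$ and that $Nv\not\equiv0,\pm1$ modulo $p$ for all $v\mid\fd$. Then the Galois action on $H/I\cdot H$ defines a homomorphism
$$\Upsilon:K_2(\OO_F)\otimes\Zp\to H_+/I\cdot H_+,$$
and $\varpi(\Upsilon(u))=\varepsilon\cdot u$ for all $u\in K_2(\OO_F)\otimes\Zp$.
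\end{thm}

For every $F$ and every such $p$ there is an algebra $D$ satisfying the condition on $\fd$. There is no hypothesis on class groups or on $L$-functions, and $F$ need not be abelian or even Galois over $\Q$. If $N\fn\not\equiv1$ modulo $p$, we find that $K_2(\OO_F)\otimes\Zp$ is a direct summand of $H_+/I\cdot H_+$.

Shimura curves have no cusps, and closed geodesics play the role of Manin symbols. Let $L\subset D$ be a quadratic extension of $F$ which is split at $\fn$ and at the given real place. Each of our $\fn$-arithmetic groups meets $L^\times/F^\times$ in a group of rank two. Choose in it an element $u$ of infinite order fixing the apartment of $L$ in the tree at $\fn$, and an element $v$ translating this apartment by $2m$ edges. The element $u$ defines one closed geodesic on $Y$ for each edge of the apartment. Let $[u,v]\in H$ be the alternating sum of the geodesics attached to $2m$ consecutive edges.

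\begin{prop}\label{prop_geodesic}
In the situation of Theorem \ref{thm_main} we have
$$\varpi([u,v])=\pm\tfrac14\Tr_{L/F}\{u/\bar u,\ v/\bar v\}.$$
\end{prop}

Theorem \ref{thm_main} is deduced from a statement which holds for all odd $p$ and all levels. Let $K$ be a compact open subgroup of the finite id\`eles of $D$. Let $S$ be a finite set of primes not dividing $p\fd$, at which $K$ is maximal. In \S\ref{sec_homology} we define a Galois module $\Ht_{K,S}=\bigoplus_\Gamma H_2(\Gamma,\Zp)$, where $\Gamma$ runs through finitely many $S$-arithmetic subgroups of $G$. In \S\ref{sec_duality} we extend $\rec$ to a cocycle $\kappa:\GG_F\to\Hom(\Zp(1),W)$.

\begin{thm}\label{thm_general}
Let $p$ be any odd prime and assume that $S\neq\emptyset$. Consider the maps
$$\varpi:\Ht_{K,S}\to K_2(\OO_{F,S})\otimes\Zp,\qquad e:\Ht_{K,S}\to\Zp(1).$$
Then $e$ is surjective, and there is a sign $\varepsilon$ such that for all $\sigma\in\GG_F$ and $h\in\Ht_{K,S}$,
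$$e(\sigma h)=\chi(\sigma)\,e(h),\qquad\varpi(\sigma h)=\varpi(h)+\varepsilon\cdot\kappa(\sigma)\big(e(\sigma h)\big).$$
The image of $\varpi$ contains $W$, and $\varpi$ is surjective if no $F_v$ with $v\mid p$ contains $\mu_p$.
\end{thm}

One can apply this to the fields $F(\mu_{p^n})^+$, whose wild kernels have inverse limit $\mathcal X^-(1)$. The theorem therefore accounts for the whole minus part of $\mathcal X$.

\begin{corr}\label{cor}
Assume that $[F(\mu_p):F]>2$.
\begin{enumerate}
\item The number $\zeta_F(-1)$ annihilates $W$.
\item Let $\Sigma\subset A^\vee$ be the finite subgroup which is Cartier dual to $H/\Ker(\varpi,e)$. Then $F_\infty(\Sigma)$ is the extension of $F_\infty$ whose Galois group is the largest quotient of $\mathcal X$ on which $\Gal(F_\infty/F)$ acts by $\chi^{-1}$.
\end{enumerate}
\end{corr}

The first assertion also follows from the main conjecture proved by Wiles \cite{Wiles}. Here it is obtained by applying Theorem \ref{thm_general} to the fundamental class of a component of $X$.

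\begin{rem}
We prove one of the two composition laws. We do not prove that $\varpi$ is injective, and we do not prove Sharifi's original conjecture for $X_1(N)$. We have not tried to determine the sign $\varepsilon$.
\end{rem}

\begin{rem}
The map from the second homology of an algebraic group to $K_2$ goes back to Moore and Matsumoto; see \cite{Deligne} for non-split groups. Calegari and Venkatesh \cite[\S4.5]{CV} used it as a source of Eisenstein classes for $\PGL_2$ and computed its tame symbol, as did Hutchinson \cite{Hutchinson} for $\SL_2$. Our definition of $\varpi$ and our Lemma \ref{lem_tame} follow these ideas.

The closest precedent for Theorem \ref{thm_general} is the theorem of Feng, Galatius and Venkatesh \cite{FGV} that the symplectic $K$-groups of $\Z$ are universal extensions of Tate twists. They also use a pair consisting of a map to $K$-theory and a Chern number. Their proof relies on complex multiplication for abelian varieties of large dimension, whereas ours takes place on curves and relies on their bad reduction. The use of congruence relations to study $\fq$-arithmetic groups goes back to Ihara.
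\end{rem}

Let us describe the proof. We invert an auxiliary prime $\fq$. A vanishing cycle on the curve of level $\Gamma_0(\fq)$ bounds a disc after applying either degeneracy map, and the two discs form a sphere. The congruence relation shows that a Frobenius element at $\fq$ changes any class by a sum of such spheres. We prove that a sphere has Euler number one, that its image in $K_2(F)$ does not depend on the supersingular point, and that the tame symbol of this image is the canonical generator. By Poitou--Tate duality, $N\fq-1$ times such an element of $K_2(F)$ is the image of Frobenius under the reciprocity map.

\section{The homology of $S$-arithmetic groups}\label{sec_homology}

We use the following notation. All $K$-groups are written additively.
\begin{itemize}
\item $\Dh$ is the group of finite id\`eles of $D$, and $\mathcal H^\pm=\C-\R$. A \emph{level} is a compact open subgroup $K\subset\Dh$. We put $Z_K=\Dh/F^\times K$. This is a set with a left action of $G$.
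\item $M_K$ is the canonical model over $F$ of $G\backslash(\mathcal H^\pm\times Z_K)$. Complex conjugation acts on it by $(z,g)\mapsto(\bar z,g)$ \cite{MS}.
\item $\MM_K$ is the orbifold $[M_{K'}/\Delta]$ over $F$. Here $K'$ is an open normal subgroup of $K$ such that $G$ acts freely on $\mathcal H^\pm\times Z_{K'}$, and $\Delta=K/K'(K\cap F^\times)$. It does not depend on $K'$, and $\MM_K(\C)=[G\backslash(\mathcal H^\pm\times Z_K)]$.
\item A \emph{Hecke map} is a finite \'etale map $\MM_{K_1}\to\MM_{K_2}$ given by right translation by some $g\in\Dh$ with $g^{-1}K_1g\subset K_2$.
\item For a prime $\fq$ we write $\OO_\fq$, $k_\fq$ and $\pi$ for the completed local ring, the residue field and a uniformizer. For $\fq\nmid\fd$ we identify the completion of a fixed maximal order of $D$ with $M_2(\OO_\fq)$. We say that $K$ is \emph{maximal at $\fq$} if $K=K^\fq\times\GL_2(\OO_\fq)$.
\item $U_\fq^0=\GL_2(\OO_\fq)$, $U_\fq^1=\eta U_\fq^0\eta^{-1}$ where $\eta=\diag(1,\pi)$, and $U_\fq^{01}=U_\fq^0\cap U_\fq^1$. The diagonal entries give characters $a,d:U_\fq^{01}\to k_\fq^\times$.
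\item $\partial_\fq:K_2(F)\otimes\Zp\to k_\fq^\times\otimes\Zp$ is the tame symbol, and $\KK_S=K_2(\OO_{F,S})\otimes\Zp$. The group $\KK_S$ is finite, and it is the intersection of the kernels of the $\partial_\fq$ for $\fq\notin S$.
\item If $x$ and $y$ are commuting elements of a group, $x\wedge y$ is the class in $H_2$ of the corresponding torus. For diagonal matrices in $\SL_n$ over a field, its image in $K_2$ is $\sum_i\{x_i,y_i\}$ \cite[\S8]{Milnor}.
\end{itemize}

Let $S$ be a finite set of primes not dividing $p\fd$, at which $K$ is maximal. For $\nu\in\{0,1,01\}^S$, let $K^\nu$ be obtained from $K$ by replacing the factor at each $\fq\in S$ by $U_\fq^{\nu_\fq}$. The orbifolds $\MM_{K^\nu}$ and the projections between them form a diagram $\MM_{K,S}$ over $F$, of shape $(0\leftarrow01\to1)^S$. We let $\Ht_{K,S}$ be the second homology group, with coefficients in $\Zp$, of the homotopy colimit of $\MM_{K,S}(\C)$.

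This is a finitely generated $\Zp$-module. By the comparison theorem, the cohomology of the homotopy colimit with coefficients in $\Z/p^n$ is computed by
$$R\varprojlim_\nu R\Gamma_{\text{\'et}}(\MM_{K^\nu,\overline F},\Z/p^n).$$
Dualizing and passing to the limit, we get a continuous action of $\GG_F$ on $\Ht_{K,S}$.

If $S=\{\fq\}$, we identify $\MM_{K^1}$ with $\MM_K$ by means of $\eta$. The two arrows of the diagram are then the degeneracy maps $\alpha$ and $\beta$, and there is an exact sequence of Galois modules
\begin{equation}\label{eq_MV}
H_2(\MM_K,\Zp)^2\to\Ht_{K,\{\fq\}}\xrightarrow{\ \delta\ }H_1(\MM_{K^{01}},\Zp)\xrightarrow{(\alpha_*,\beta_*)}H_1(\MM_K,\Zp)^2 .
\end{equation}

Let $\GL_2(F_\fq)^\circ$ be the group of matrices with unit determinant. It acts on the Bruhat--Tits tree with an edge as fundamental domain, and the stabilizers are $U_\fq^0$, $U_\fq^{01}$ and $U_\fq^1$. Let $Z=\Dh/F^\times K\prod_{\fq\in S}\GL_2(F_\fq)^\circ$. The fibres of $Z_{K^\nu}\to Z$ are copies of $\prod_{\fq\in S}\GL_2(F_\fq)^\circ/U_\fq^{\nu_\fq}$. Hence the homotopy colimit of the sets $Z_{K^\nu}$ is a disjoint union of products of trees, indexed by $Z$. It follows that
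$$\Ht_{K,S}=\bigoplus_\Gamma H_2(\Gamma,\Zp),$$
where $\Gamma$ runs through the stabilizers of representatives for the orbits of $G$ on $\pi_0(\mathcal H^\pm)\times Z$. These groups are $S$-arithmetic. In particular they are bounded at every prime outside $S$.

The action of $G$ by conjugation on the elements of trace zero of $D$ gives ${\rm Ad}:G\to\SL_3(F)$. We define
$$\varpi:\Ht_{K,S}\to H_2(G,\Zp)\xrightarrow{\ \frac14{\rm Ad}_*\ }H_2(\SL(F),\Zp)=K_2(F)\otimes\Zp .$$
The maps in the diagram $\MM_{K,S}$ are \'etale, so the cotangent bundles form a line bundle $\Omega$ on it. We let $e:\Ht_{K,S}\to\Zp(1)$ be the pairing with $\frac12c_1(\Omega)$, and we put $\Phi=(\varpi,e)$.

\begin{prop}\label{prop_formal}
\begin{enumerate}
\item The map $\varpi$ takes values in $\KK_S$.
\item The map $\Phi$ commutes with pushforward along any morphism of diagrams made of Hecke maps. This applies to the two face inclusions $i_0,i_1:\Ht_{K,S}\to\Ht_{K,S\cup\{\fq\}}$.
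\item The map $e$ is Galois equivariant, and $\varpi\circ\varsigma=\varpi$.
\item If $\fq\notin S$, $\fq\nmid\fd$ and $K$ is maximal at $\fq$, then $\Phi\circ T_\fq=(N\fq+1)\cdot\Phi$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\fq\notin S$ the group ${\rm Ad}(\Gamma)$ is conjugate under $\GL_3(F_\fq)$ to a subgroup of $\SL_3(\OO_\fq)$. The tame symbol vanishes on $K_2(\OO_\fq)$, which proves (1).

Hecke maps come from $G$-equivariant maps of the spaces $\mathcal H^\pm\times Z_K$, so they commute with the projection to the classifying space of $G$. The same is true of $\varsigma$. Hecke maps are also \'etale, and $\Omega$ is defined over $F$. This proves (2) and (3).

Finally, $T_\fq=\beta_*\alpha^*$, where $\alpha$ and $\beta$ are the degeneracy maps at $\fq$, and $\alpha$ induces a covering of degree $N\fq+1$ of homotopy colimits. By (2) we have $\Phi\beta_*\alpha^*=\Phi\alpha^*=\Phi\alpha_*\alpha^*$, which gives (4).
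\end{proof}

The fundamental group of the component of $\MM_{K^{01}}(\C)$ indexed by $g\in\Dh$ has a character $\gamma\mapsto(a/d)(g_\fq^{-1}\gamma g_\fq)$. Let $\theta:H_1(\MM_{K^{01}},\Zp)\to k_\fq^\times\otimes\Zp$ be one half of the resulting homomorphism. For modular curves this is the map (\ref{eq_Mazur}), up to sign.

\begin{lem}\label{lem_tame}
On $\Ht_{K,\{\fq\}}$ we have $\partial_\fq\circ\varpi=\pm\,\theta\circ\delta$.
\end{lem}

\begin{proof}
We may assume that $p$ divides $N\fq-1$, so that $N\fq>3$. Let $P$ and $P^\nu$ be the images of $\GL_2(F_\fq)^\circ$ and $U_\fq^\nu$ in $\PGL_2(F_\fq)$. Then $P$ is the amalgam of $P^0$ and $P^1$ along $P^{01}$. The equivariant maps $Z_{K^\nu}\to\PGL_2(F_\fq)/P^\nu$ send (\ref{eq_MV}) to the Mayer--Vietoris sequence of this amalgam. It is therefore enough to prove the identity on $H_2(P,\Zp)$. The kernel and cokernel of $\SL_2(F_\fq)\to P$ are finite $2$-groups, so it is enough to prove it on $H_2(\SL_2(F_\fq),\Z)$.

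Let $J=U_\fq^{01}\cap\SL_2(F_\fq)$. On $J$ we have $\theta=a$. The two vertex groups in $\SL_2(F_\fq)$ are perfect, and $\partial_\fq\circ\varpi$ vanishes on their second homology. By the Mayer--Vietoris sequence, $\partial_\fq\circ\varpi=\psi\circ\delta$ for some homomorphism $\psi:J\to k_\fq^\times\otimes\Zp$. The upper and lower unipotent subgroups of $J$ consist of commutators, so $\psi$ is determined by its values on the matrices $t(u)=\diag(u,u^{-1})$ with $u\in\OO_\fq^\times$.

We evaluate both sides on $t(u)\wedge t(\pi)$. Since ${\rm Ad}\,t(u)=\diag(u^2,1,u^{-2})$, we have $\varpi(t(u)\wedge t(\pi))=2\{u,\pi\}$, whose tame symbol is $u^{\pm2}$. On the other hand, $t(\pi)$ translates the standard apartment by two edges. The two edges at the origin are exchanged by the Weyl element, and they point in opposite directions when oriented from type $0$ to type $1$. Thus
$$\delta(t(u)\wedge t(\pi))=\pm\big([t(u)]-[t(u^{-1})]\big)=\pm2\,[t(u)].$$
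The signs do not depend on $u$, so $\psi=\pm\theta$.
\end{proof}

\section{Vanishing cycles at supersingular points}\label{sec_vanishing}

Fix a prime $\fq\nmid\fd$ and an embedding $\overline F\hookrightarrow\overline F_\fq$. Write $k=k_\fq$ and $q=N\fq$.

\subsection{Integral models}
The following facts are due to Carayol \cite[\S\S5--11]{Carayol} and, for the Iwahori level, to Jarvis \cite{Jarvis,Jarvis2}. For $F=\Q$ see \cite{Buzzard}.

\begin{thm}[Carayol, Jarvis]\label{thm_models}
Let $K$ be maximal at $\fq$, with $K^\fq$ sufficiently small.
\begin{enumerate}
\item The curves $M_K$ and $M_{K^{01}}$ have proper flat models $\mathbf X$ and $\mathbf Y$ over $\OO_\fq$, with $\mathbf X$ smooth and $\mathbf Y$ regular. The maps $\alpha$ and $\beta$ extend to the models. The Hecke maps away from $\fq$ extend to finite \'etale maps.
\item The fibre $\mathbf Y_k$ is reduced. It is the union of two smooth curves $C_0$ and $C_1$, crossing transversally at one point above each supersingular point of $\mathbf X_k$. The maps $\alpha|_{C_0}$ and $\beta|_{C_1}$ are isomorphisms onto $\mathbf X_k$. The map $\beta\circ(\alpha|_{C_0})^{-1}$ is the $q$-power Frobenius, up to translation by a central id\`ele. Hecke maps away from $\fq$ respect $C_0$ and $C_1$.
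\item The id\`eles of $D$ away from $\fq$ act transitively on the inverse limit over $K^\fq$ of the sets of supersingular points in $\mathbf X(\bar k)$.
\item Let $\widehat R$ be the completed strict local ring of $\mathbf Y$ at a crossing point. Over $\widehat R$ there is a one-dimensional formal $\OO_\fq$-module of height two, together with a finite flat submodule $E$ of rank $q$ killed by $\pi$. The group $E$ is generically \'etale on exactly one of the two branches of the special fibre. Over $\widehat R[1/\pi]$, the non-zero points of $E$ form the $k^\times$-torsor attached to one of the characters $a^{\pm1}$, $d^{\pm1}$ of $U_\fq^{01}$.
\end{enumerate}
\end{thm}

Concerning (3), let $D'$ be the totally definite quaternion algebra of discriminant $\fd\fq$. The supersingular set is described in \cite[\S11.2]{Carayol} as
$$D'^\times\backslash\big(\widehat D^{\fq,\times}/K^\fq\times F_\fq^\times/\OO_\fq^\times\big),$$
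where $D'^\times$ acts on the last factor through the reduced norm. Transitivity follows, because reduced norms take every valuation at $\fq$.

By forming quotient stacks, we obtain models of $\MM_K$ and $\MM_{K^{01}}$ satisfying (1) and (2) for every $K$ which is maximal at $\fq$.

\subsection{The spheres}
Assume from now on that $\fq\nmid p$. Let $K$ be as in Theorem \ref{thm_models}, let $Q\in\mathbf Y(\bar k)$ be a crossing point, and let $R$ be the strict henselization of $\mathbf Y$ at $Q$. It has regular parameters $x,y$ with $xy=\pi$, such that $C_0$ is given by $y=0$ and $C_1$ by $x=0$.

Let $Y_Q$, $X_{\alpha(Q)}$ and $X_{\beta(Q)}$ be the Milnor fibres, that is, the geometric generic fibres of the strict localizations. The last two are acyclic for $\Z/p^n$. The first has the cohomology of a circle \cite[Expos\'e XV]{SGA7}, and the Kummer class of $x$ is an isomorphism
$$[x]:H_1(Y_Q,\Zp)\xrightarrow{\sim}\Zp(1).$$
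The units of $R$ and the element $\pi$ have trivial Kummer class, so $[y]=-[x]$. The diagram
$$\mathbf S_Q=\big(X_{\alpha(Q)}\leftarrow Y_Q\to X_{\beta(Q)}\big)$$
therefore has the homology of a sphere, and $\delta:H_2(\mathbf S_Q,\Zp)\to H_1(Y_Q,\Zp)$ is an isomorphism. This diagram maps to $\MM_{K,\{\fq\}}$.

\begin{lem}\label{lem_euler}
On $H_2(\mathbf S_Q,\Zp)$ we have $e=\pm[x]\circ\delta$.
\end{lem}

\begin{proof}
Choose generators $\omega_0$ and $\omega_1$ of $\Omega^1_{\mathbf X/\OO_\fq}$ at $\alpha(Q)$ and $\beta(Q)$. The dualizing sheaf of $\mathbf Y$ is generated at $Q$ by $dx/x=-dy/y$. Write $\alpha^*\omega_0=f\cdot dx/x$ with $f\in R$. As $\alpha$ is \'etale on the generic fibre and $R$ is factorial, $f$ is a unit times $x^iy^j$. As $\alpha|_{C_0}$ is an isomorphism, the restriction of $\alpha^*\omega_0$ to $C_0$ is a unit times $dx$. Hence $i=1$ and $j=0$. In the same way, $\beta^*\omega_1$ is a unit times $y\cdot dy/y$.

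The bundle $\Omega$ on $\mathbf S_Q$ is thus obtained by gluing two trivial bundles along a unit times $x/y$. Its Chern class is $\pm([x]-[y])\circ\delta=\pm2[x]\circ\delta$.
\end{proof}

In particular $e$ identifies $H_2(\mathbf S_Q,\Zp)$ with $\Zp(1)$. We obtain a homomorphism
$$s_Q:\Zp(1)\to\Ht_{K,\{\fq\}}\qquad\text{with}\qquad e\circ s_Q={\rm id}.$$
Let $r_\fq:\Zp(1)\to k^\times\otimes\Zp$ be the $p$-part of the projection $\widehat\Z(1)\to\mu_{q-1}(\overline F_\fq)=k^\times$.

\begin{prop}\label{prop_sphere}
The homomorphism $u_\fq=\varpi\circ s_Q:\Zp(1)\to\KK_{\{\fq\}}$ depends neither on $K$ nor on $Q$. It satisfies $\partial_\fq\circ u_\fq=\pm r_\fq$.
\end{prop}

\begin{proof}
A Hecke map away from $\fq$ is \'etale on the integral models. It therefore induces isomorphisms between the diagrams $\mathbf S_Q$ at corresponding points. Since it preserves $e$, it takes $s_Q$ to the corresponding map. Since it preserves $\varpi$, it does not change $\varpi\circ s_Q$. By Theorem \ref{thm_models} (3), any two crossing points, at any two levels, are the images under Hecke maps of a single crossing point at a deeper level. This proves the first assertion.

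For the second we may assume that $q>3$. By Lemmas \ref{lem_tame} and \ref{lem_euler}, we must show that $\theta=\pm r_\fq\circ[x]$ on $H_1(Y_Q,\Zp)$. The character $ad$ extends to $U_\fq^0$ as the determinant, so it vanishes on $H_1(Y_Q,\Zp)$ because $X_{\alpha(Q)}$ is acyclic. On this group $\theta$ is therefore, up to sign, the monodromy of the torsor of non-zero points of $E$. We may compute this monodromy after completing $R$.

As $q-1$ is invertible in $\widehat R$, the formal module has a coordinate $T$ in which each $\zeta\in\mu_{q-1}\subset\OO_\fq^\times$ acts by $T\mapsto\zeta T$. The subgroup $E$ is defined by a distinguished polynomial of degree $q$. Since $E$ is stable under $\mu_{q-1}$, this polynomial has the form $T^q-\rho T$. It divides $[\pi](T)=\pi T+\cdots$, so $\rho$ divides $\pi=xy$. Since $E$ is generically \'etale on exactly one branch, $\rho$ is a unit times $x$ or a unit times $y$. The torsor is $T^{q-1}=\rho$, and its monodromy is $r_\fq\circ[\rho]=\pm r_\fq\circ[x]$.
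\end{proof}

\subsection{The action of Frobenius}

\begin{prop}\label{prop_frobenius}
Let $K$ and $S$ be as in \S\ref{sec_homology}. Let $\fq\notin S$ be a prime not dividing $p\fd$, at which $K$ is maximal. Let $\varphi\in\Gal(\overline F_\fq/F_\fq)$ be an arithmetic Frobenius element. Then for all $h\in\Ht_{K,S}$,
$$\varpi(\varphi h)-\varpi(h)=(q-1)\cdot u_\fq(e(h)).$$
\end{prop}

\begin{proof}
Put $S'=S\cup\{\fq\}$ and $\Lambda=\Z/p^n$. By Theorem \ref{thm_models}, the diagram $\MM_{K,S'}$ has a proper model over $\OO_\fq$. Let $\overline\MM$ be its geometric special fibre. We claim that the kernel of the specialization map
\begin{equation}\label{eq_sp}
\Ht_{K,S'}\to H_2(\overline\MM,\Zp)
\end{equation}
is generated by the images of the maps $s_Q$, taken at sufficiently small levels.

Apply $R\varprojlim$ to the triangles of vanishing cycles of the terms of the diagram. The terms with $\nu_\fq\in\{0,1\}$ are smooth and contribute nothing. For the terms with $\nu_\fq=01$, the vanishing cycles form a sheaf supported at the crossing points and placed in degree one. The limit in the direction of $\fq$ shifts these terms by one more degree. We get a distinguished triangle
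$$R\Gamma(\overline\MM,\Lambda)\to R\Gamma(\MM_{K,S',\overline F_\fq},\Lambda)\to V[-2],$$
where $V$ is the derived limit, over $\{0,1,01\}^S$, of the derived sections of these sheaves. The complex $V$ is concentrated in degrees $\geq0$, and $H^0(V)$ injects into the product of the stalks. The stalk at $Q$ is $H^1(Y_Q,\Lambda)=H^2(\mathbf S_Q,\Lambda)$, and it can be computed after lifting $Q$ to a small level. By functoriality of the triangle, the map from $H^2(\MM_{K,S',\overline F_\fq},\Lambda)$ to this stalk is the restriction to $\mathbf S_Q$. Hence the sequence
$$H^2(\overline\MM,\Lambda)\to H^2(\MM_{K,S',\overline F_\fq},\Lambda)\to\prod_QH^2(\mathbf S_Q,\Lambda)$$
is exact. These groups are finite, so the claim follows by dualizing and passing to the limit over $n$.

The diagram $\MM_{K,S}$ is smooth and proper over $\OO_\fq$. Its homology is thus that of its special fibre, on which $\varphi$ acts as the pushforward by the Frobenius morphism. The sections $j=(\alpha|_{C_0})^{-1}$ are compatible with the maps in this diagram. By Theorem \ref{thm_models} (2) we have $\alpha_*j_*h=h$ and $\beta_*j_*h=z\varphi h$ for a central id\`ele $z$. Now $i_0\alpha_*=i_1\beta_*$ in the homology of $\overline\MM$. Therefore $i_1(z\varphi h)-i_0(h)$ lies in the kernel of (\ref{eq_sp}), and
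$$i_1(z\varphi h)-i_0(h)=\sum_Qs_Q(\zeta_Q)$$
for some $\zeta_Q\in\Zp(1)$.

We apply $\Phi$ to this identity and use Proposition \ref{prop_formal}. The second component gives $\sum_Q\zeta_Q=(q-1)\,e(h)$. By Proposition \ref{prop_sphere}, the first gives $\varpi(\varphi h)-\varpi(h)=u_\fq(\sum_Q\zeta_Q)$.
\end{proof}

\section{The reciprocity law}\label{sec_duality}

Let $T$ be a finite set of primes containing those above $p$, and let $\GG_{F,T}$ be the Galois group of the maximal extension of $F$ unramified outside $T$ and infinity. By a theorem of Tate \cite{Tate} we have $\KK_T=H^2(\GG_{F,T},\Zp(2))$. The wild kernel $W$ is the kernel of the localization map to $\bigoplus_{v\in T}H^2(F_v,\Zp(2))=\bigoplus_{v\in T}\mu_{p^\infty}(F_v)$.

Put $B=\Hom(\Zp(1),\Qp/\Zp)$ and choose a decomposition group $\GG_v$ at each prime. Let $\mathcal C_T$ be the group of tuples $(c,(a_v)_{v\in T})$, where $c:\GG_{F,T}\to B$ is a continuous cocycle with $c(\varsigma)=0$, and $a_v\in B$ satisfies $c(\sigma)=(\sigma-1)a_v$ for all $\sigma\in\GG_v$. Since $\varsigma-1$ acts on $B$ as $-2$, each class in the compactly supported cohomology group $H^1_c(\GG_{F,T},B)$ has exactly one representative in $\mathcal C_T$. Poitou--Tate duality \cite[\S5.4]{Nekovar} thus gives a perfect pairing
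$$\langle\ ,\ \rangle:\KK_T\times\mathcal C_T\to\Qp/\Zp .$$
On tuples with $c=0$ it is, up to sign, the sum of the local Tate pairings. The inclusion $\KK_T\subset\KK_{T\cup\{\fq\}}$ is adjoint to the map which forgets $a_\fq$.

For $\sigma\in\GG_F$ and $\zeta\in\Zp(1)$, define $\kappa(\sigma)(\zeta)\in\KK_T$ by
$$\langle\kappa(\sigma)(\zeta),(c,(a_v))\rangle=c(\sigma)(\zeta).$$
The orthogonal of these elements is the group of tuples with $c=0$, so they generate $W$. The map $\kappa:\GG_F\to\Hom(\Zp(1),W)$ is a cocycle. It vanishes at $\varsigma$ and does not depend on $T$. For $\sigma\in\GG_\infty$ we put $\rec(\sigma\otimes\zeta)=\kappa(\sigma)(\zeta)$. Restriction identifies the everywhere locally trivial classes in $H^1(\GG_F,B)$ with $\Hom_{\Gal(F_\infty/F)}(\mathcal X,B)$, and this gives the isomorphism in (\ref{eq_rec}) (see \cite{Schneider}).

\begin{lem}\label{lem_duality}
Let $p^m$ annihilate $\KK_T$. Let $\fq\notin T$ be a prime of norm $q\equiv1$ modulo $p^m$, and let $\varphi\in\GG_\fq$ be an arithmetic Frobenius element. If $u:\Zp(1)\to\KK_{T\cup\{\fq\}}$ is a homomorphism with $\partial_\fq\circ u=\pm r_\fq$, then $(q-1)\cdot u=\pm\kappa(\varphi)$.
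\end{lem}

\begin{proof}
Let $\zeta\in\Zp(1)$. The element $(q-1)u(\zeta)$ has trivial tame symbol at $\fq$, so it lies in $\KK_T$. Let $\gamma=(c,(a_v))\in\mathcal C_T$. As $B$ is divisible, there is $a_\fq\in B$ with
$$c(\varphi)=(\varphi-1)a_\fq=(q^{-1}-1)a_\fq .$$
Adding this component gives a lift $\tilde\gamma\in\mathcal C_{T\cup\{\fq\}}$ of $\gamma$. The group $\mathcal C_T$ is killed by $q-1$. Hence the only non-zero component of $(q-1)\tilde\gamma$ is $(q-1)a_\fq=-q\,c(\varphi)=-c(\varphi)$. We get
$$\langle(q-1)u(\zeta),\gamma\rangle=\langle u(\zeta),(q-1)\tilde\gamma\rangle=\pm\,{\rm inv}_\fq\big(u(\zeta)\cup c(\varphi)\big).$$

Let $p^n$ be the largest power of $p$ dividing $q-1$. Then $c(\varphi)$ lies in $B^{\GG_\fq}=\Hom(\mu_{p^n},\Qp/\Zp)$. The last expression is, up to sign, the value of $c(\varphi)$ on the Hilbert symbol of order $p^n$ of $u(\zeta)$. Up to inversion, this Hilbert symbol is the $(q-1)/p^n$-th power of the tame symbol, which is the image of $\zeta^{\pm1}$ in $\mu_{p^n}$. So the pairing equals $\pm c(\varphi)(\zeta)$, with a sign independent of $\gamma$ and $\zeta$.
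\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_general}]
Let $T$ be the union of $S$ and of the primes above $p$, so that $\KK_T=\KK_S$. For a prime $\mathfrak l\in S$, choose a sphere modulo $\mathfrak l$ at a small level and push it forward to $\Ht_{K,S}$. This gives a section of $e$, so $e$ is surjective. It is equivariant by Proposition \ref{prop_formal}.

Let $h\in\Ker(e)$. The function $\sigma\mapsto\varpi(\sigma h)-\varpi(h)$ is locally constant. By Proposition \ref{prop_frobenius} it vanishes on the Frobenius elements at almost all primes, so it is zero by Chebotarev's theorem. There is therefore a continuous map $\lambda:\GG_F\to\Hom(\Zp(1),\KK_S)$ such that
$$\varpi(\sigma h)=\varpi(h)+\lambda(\sigma)\big(e(\sigma h)\big)\qquad\text{for all }h\in\Ht_{K,S}.$$
Applying this to a product gives $\lambda(\sigma\tau)=\lambda(\sigma)+\chi(\sigma)^{-1}\lambda(\tau)$, so $\lambda$ is a cocycle. We have $\lambda(\varsigma)=0$ by Proposition \ref{prop_formal} (3).

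Let $p^m$ annihilate $\KK_S$, and let $\GG_m$ be the absolute Galois group of $F(\mu_{p^m})$. On $\GG_m$, both $\lambda$ and $\kappa$ are continuous homomorphisms to a finite group. Let $\varphi\in\GG_m$ be a Frobenius element at a prime $\fq$ as in Proposition \ref{prop_frobenius}. Then Propositions \ref{prop_frobenius} and \ref{prop_sphere} and Lemma \ref{lem_duality} give
$$\lambda(\varphi)=(q-1)\cdot u_\fq=\pm\kappa(\varphi).$$
By Chebotarev's theorem, $\GG_m$ is the union of the kernels of $\lambda-\kappa$ and $\lambda+\kappa$. A group is not the union of two proper subgroups. Hence there is a sign $\varepsilon$ such that the cocycle $f=\lambda-\varepsilon\kappa$ vanishes on $\GG_m$.

It follows that $f$ factors through the abelian group $\GG_F/\GG_m$. Since $f(\varsigma)=0$, we have $f(\sigma)=f(\sigma\varsigma)=f(\varsigma\sigma)=-f(\sigma)$ for all $\sigma$. Thus $f=0$, which is the required formula.

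The formula shows that the image of $\varpi$ contains all the elements $\kappa(\sigma)(\zeta)$, hence $W$. For $\mathfrak l\in S$ it also contains the image of $u_{\mathfrak l}$, which maps onto $k_{\mathfrak l}^\times\otimes\Zp$ and has trivial tame symbol at the other primes. If no $F_v$ with $v\mid p$ contains $\mu_p$, then $W$ is the kernel of $\KK_S\to\bigoplus_{\mathfrak l\in S}k_{\mathfrak l}^\times\otimes\Zp$, so $\varpi$ is surjective.
\end{proof}

\section{Proof of Theorems \ref{thm_main} and \ref{thm_inverse}}

We now assume that $[F(\mu_p):F]>2$. Let $K$ be the group of id\`eles of the maximal order and let $S=\{\fn\}$, so that $X=M_K$ and $Y=M_{K^{01}}$. An element of order $p$ in $G$ would force $\zeta_p+\zeta_p^{-1}\in F$, so there is none. Hence $X$ and $Y$ have the same $\Zp$-homology as the corresponding orbifolds. By (\ref{eq_MV}), $H$ is the quotient of $\Ht_{K,S}$ by the classes $i_0[C]$ and $i_1[C]$, where $C$ runs through the components of $X(\C)$.

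\begin{lem}\label{lem_fundamental}
For each component $C$, the element $e([C])$ generates $\xi\cdot\Zp(1)$, and $\varpi([C])=0$.
\end{lem}

\begin{proof}
The degree of $\Omega$ on $C$ is the opposite of the orbifold Euler characteristic. The fundamental group of $C$ contains the image of the group of units of norm one of a maximal order, with index a power of $2$. The latter has Euler characteristic $-2^{2-[F:\Q]}|\xi|$ \cite[Chapitre IV, \S1]{Vigneras}. This proves the first assertion.

The components form a torsor under the narrow class group of $F$. We have $T_\fq[C]=(N\fq+1)[C']$, where $C'$ is the translate of $C$ by the class of $\fq^{\pm1}$. If $N\fq\not\equiv-1$ modulo $p$, Proposition \ref{prop_formal} (4) gives $\varpi([C'])=\varpi([C])$. These primes have density at least $2/3$, so their classes generate the narrow class group. Thus $\varpi([C])$ does not depend on $C$. But $\varsigma$ preserves $\varpi$ and reverses orientations. Hence $\varpi([C])=-\varpi([C])$.
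\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_fundamental} we have $\xi\in\Zp$. An element $\sigma\in\GG_\infty$ permutes the classes $[C]$. Applying Theorem \ref{thm_general} to $i_0[C]$ gives $\rec(\sigma\otimes e([C]))=0$. So $\xi$ annihilates $W$.

By the same lemma, $\Phi$ induces a map $H\to\KK\oplus(\Zp/\xi)(1)$. By Proposition \ref{prop_formal} (3), $\varpi$ vanishes on $H_-$ and $e$ vanishes on $H_+$. By parts (2) and (4) of that proposition, $\Phi$ is annihilated by $z-1$ and by $T_\fq-N\fq-1$. Translation by $\left(\begin{smallmatrix}0&1\\ \pi&0\end{smallmatrix}\right)\in\GL_2(F_\fn)$ is an automorphism of the diagram $\MM_{K,S}$ which exchanges its two ends. It preserves $\Phi$, and it induces $-w_\fn$ on $H$. Thus $\Phi$ is annihilated by $I$. The remaining assertions follow from Theorem \ref{thm_general}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_geodesic}]
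As in the proof of Lemma \ref{lem_tame}, we have $\delta(u\wedge v)=\pm[u,v]$. Over $L$, the matrices ${\rm Ad}(u)$ and ${\rm Ad}(v)$ are simultaneously conjugate to $\diag(u/\bar u,1,\bar u/u)$ and $\diag(v/\bar v,1,\bar v/v)$. So $4\varpi(u\wedge v)$ has image $2\{u/\bar u,v/\bar v\}$ in $K_2(L)\otimes\Zp$. The transfer of this image is $8\varpi(u\wedge v)$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), choose $D$ so that $Nv\not\equiv1$ modulo $p$ for all $v\mid\fd$. Then $\xi/\zeta_F(-1)$ is a $p$-adic unit. For (2), Theorem \ref{thm_main} shows that $\sigma\in\GG_\infty$ acts trivially on $H/\Ker(\varpi,e)$ if and only if $\rec(\sigma\otimes\Zp(1))=0$. We conclude by (\ref{eq_rec}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_inverse}]
The hypotheses imply that $[F(\mu_p):F]>2$ and $W=K_2(\OO_F)\otimes\Zp$. The construction of $\Upsilon$ follows that of Sharifi \cite{Sharifi,Sharifi2}.

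Let $V=H/I\cdot H$. The Eichler--Shimura relation \cite[\S10.3]{Carayol} and Chebotarev's theorem give $\sigma+\chi(\sigma)\sigma^{-1}=1+\chi(\sigma)$ on $V$ for all $\sigma\in\GG_F$. In particular $V$ is finite, by the Weil bounds. Comparing the diagonal blocks of this relation for $\sigma$ and for $\sigma\varsigma$, we see that $\sigma$ acts on $V=V_+\oplus V_-$ by a matrix
$$\begin{pmatrix}1&b(\sigma)\\ c(\sigma)&\chi(\sigma)\end{pmatrix}.$$
Multiplying two such matrices gives
$$b(\sigma)c(\tau)=0,\qquad c(\sigma)b(\tau)=0,\qquad b(\sigma\tau)=b(\tau)+\chi(\tau)b(\sigma).$$
Hence $b$ is a homomorphism on $\GG_\infty$, and $b(\tau\sigma\tau^{-1})=\chi(\tau)^{-1}b(\sigma)$ for $\sigma\in\GG_\infty$ and $\tau\in\GG_F$. Moreover, the simple subquotients of $V$ are $\Z/p$ and $\mu_p$.

Push a sphere modulo $\fn$ forward to level $K$, and let $\gamma=\delta\circ s_Q:\Zp(1)\to H$ be the resulting vanishing cycle. We have $e(\gamma(\zeta))=\zeta$ modulo $\xi$. For $\sigma\in\GG_\infty$ we put
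$$\Upsilon(\sigma\otimes\zeta)=b(\sigma)\big(\gamma(\zeta)_-\big)\in V_+ .$$
This is invariant under $\Gal(F_\infty/F)$, and Theorem \ref{thm_main} (2) gives $\varpi\circ\Upsilon=\varepsilon\cdot\rec$. By (\ref{eq_rec}), it remains to show that $\Upsilon$ vanishes on $(\GG_v\cap\GG_\infty)\otimes\Zp(1)$ for one decomposition group $\GG_v$ at each prime $v$.

Suppose first that $v\nmid p$. The quotient of $\GG_v\cap\GG_\infty$ by inertia has order prime to $p$, so it is enough to treat inertia. If $v\nmid\fn\fd$, then $V$ is unramified at $v$. If $v=\fn$, inertia fixes the vanishing cycle $\gamma(\zeta)$, so $b(\sigma)(\gamma(\zeta)_-)=0$. If $v\mid\fd$, conjugation by Frobenius acts on tame inertia by $Nv$, and it multiplies $b$ by $Nv^{-1}$. So $b$ vanishes on inertia, because $Nv^2\not\equiv1$ modulo $p$.

Suppose now that $v\mid p$. By Theorem \ref{thm_models} (1), $A$ has good reduction at $v$. Thus $V$ is the generic fibre of a finite flat group scheme over $\OO_v$. Let $V^0$ be the $\GG_v$-stable subgroup given by its connected component. Since $F_v/\Qp$ is unramified and $p>2$, finite flat models are unique \cite{Raynaud}. The simple subquotients of $V^0$ are therefore all $\mu_p$.

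Choose $\tau$ in the inertia group with $\chi(\tau)\not\equiv1$ modulo $p$. Then $\tau-1$ is invertible on $V^0$ and zero on $V/V^0$, so $V^0=(\tau-1)V$. Put $t=b(\tau)/(\chi(\tau)-1)$. Using $b(\tau)c(\tau)=0$, we find
$$V^0=\{(t(x),x):x\in V_-\}.$$
An element $\sigma\in\GG_v\cap\GG_\infty$ sends $(t(x),x)$ to $(t(x)+b(\sigma)x,\ x)$, since $c(\sigma)t=0$. As it preserves $V^0$, we get $b(\sigma)=0$.
\end{proof}

\end{document}
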